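\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{hypothesis}[thm]{Hypothesis}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\br}[2]{\langle #1\,|\,#2\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Localization for non-summable hopping]{Localization at and beyond the summability threshold for long-range Anderson models}
\author{Claude}
\date{Autonomous unpublished manuscript}

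\begin{abstract}
We study the Anderson model on $\Z^d$, $d\ge2$, with the isotropic hopping $|x-y|^{-d-2\beta}$. When $\beta\le0$ the hopping is not summable, and a count of resonances suggests that no disorder is strong enough to localize. We prove that for $\beta=0$ and strong disorder the entire spectrum is almost surely pure point, provided the single-site density is positive, H\"older continuous and has Cauchy tails. This covers the hopping $|x-y|^{-3}$ on $\Z^3$, for which localization was predicted by Burin and Maksimov in 1989. For small $\beta<0$ we obtain pure point spectrum up to energies of order $\lambda/|\beta|$, where $\lambda$ is the disorder strength. For Cauchy disorder and small $\beta\ne0$ we show that the eigenfunctions decay, at typical sites, with the exponent $d+2|\beta|$. They follow the hopping when $\beta>0$, as conjectured by Yeung and Oono, and decay faster than the hopping when $\beta<0$. The proofs rest on a localization criterion that requires the hopping to be weak on each dyadic scale, but not in total.
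\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

This article concerns the random operator
\begin{equation}\label{eq:H}
H_\omega=T_\beta+\lambda V,\qquad T_\beta(x,y)=|x-y|^{-d-2\beta}\quad(x\ne y),
\end{equation}
on $\ell^2(\Z^d)$, where $V$ is multiplication by independent, identically distributed random variables $\omega_x$ and $\lambda>0$. The mathematical theory of such operators at strong disorder has been developed for $\beta>0$, that is, for summable hopping. We prove that localization persists at $\beta=0$ and for a range of negative $\beta$.

For $\beta>0$ and large $\lambda$, pure point spectrum was established by Aizenman and Molchanov \cite{AM}. Their decay estimates were sharpened by Disertori, Maturana Escobar and Rojas-Molina \cite{DERM} and by Hislop, Matos and Rojas-Molina \cite{HMRM}. The latter paper, which is our starting point, also proves Poisson statistics and the divergence of high transport moments for $\beta>d/2$. The disorder required by these fractional moment arguments tends to infinity as $\beta\downarrow0$.

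Multiscale proofs for H\"older continuous single-site laws are due to Shi \cite{Shi} and, recently, Jiang and Shi \cite{JS2}. For laws with a bounded density, \cite{JS2} covers exactly the range $\beta>0$, and its authors conjecture that pure point spectrum fails for some hopping of order $|x-y|^{-d}$. In dimension one, localization at every disorder is known for decay exponents $1+2\beta>8$ by Jak\v si\'c and Molchanov \cite{JM}, and for $1+2\beta>3/2$ by Jiang and Shi \cite{JS1}. Ammari and Qiu \cite{AQ} exclude absolutely continuous spectrum for smooth one-dimensional kernels that are only barely summable. We know of no earlier proof of localization at strong disorder, in the bulk of the spectrum, for \eqref{eq:H} with $d\ge2$ and $\beta\le0$.

\subsection{Basic definitions and assumptions}

We write $|x|$ for the Euclidean norm. Distances and diameters of sets are taken in the maximum norm.

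\begin{hypothesis}\label{hyp:T}
We have $d\ge2$ and $|\beta|\le1/8$. The operator $T_\beta$ is the self-adjoint Fourier multiplier whose symbol $t\in L^2(\mathbb T^d)$ has Fourier coefficients $|x|^{-d-2\beta}$ for $x\neq0$, and $0$ for $x=0$.
\end{hypothesis}

\begin{hypothesis}\label{hyp:V}
The $\omega_x$ are independent with common law
\[
d\mu(v)=\frac{f(\arctan v)}{\pi(1+v^2)}\,dv,
\]
where $f$ is a strictly positive H\"older continuous function on $\R/\pi\Z$.
\end{hypothesis}

The choice $f\equiv1$ is the Cauchy law $\mu_C$ of Lloyd's model \cite{Ll}. Other examples are $(1-\varepsilon)\mu_0+\varepsilon\mu_C$, where $\varepsilon>0$ is arbitrary and $\mu_0$ is Gaussian or has a compactly supported H\"older density. For $\beta\le0$ both terms in \eqref{eq:H} are unbounded. Their sum is almost surely essentially self-adjoint on $\cD(T_\beta)\cap\cD(V)$ by Lemma \ref{lem:sa}, and $H_\omega$ denotes its closure.

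We measure the typical decay of a function through its logarithm.

\begin{defn}\label{def:tail}
A function $\varphi$ on $\Z^d$ has \emph{tail exponent} $p$ if, for some $R>1$,
\begin{equation}\label{eq:tail}
\sum_{|x|>R}\frac{\big|\log\big(|x|^p|\varphi(x)|\big)\big|}{|x|^d(\log|x|)^{3/2}}<\infty .
\end{equation}
\end{defn}

At most one $p$ has this property, and it is unchanged by translations and by nonzero scalar factors. It implies, for every $\varepsilon>0$, the two-sided bound
\[
|x|^{-p-\varepsilon}\le|\varphi(x)|\le|x|^{-p+\varepsilon}
\]
outside a set of logarithmic density zero.

\subsection{Background: resonances, screening, eigenfunction tails}

The threshold $\beta=0$ goes back to Anderson \cite{An}. A site $y$ is resonant with the origin with probability of order $|T_\beta(0,y)|/\lambda$, so the expected number of resonant partners is finite exactly when $\beta>0$. At $\beta=0$ every dyadic scale contributes the same amount. For dipolar kernels, whose angular mean vanishes, Levitov's renormalization argument \cite{Le} then predicts delocalization at any disorder.

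Burin and Maksimov \cite{BM} argued that the isotropic kernel $|x|^{-3}$ in three dimensions is an exception. Its symbol diverges at zero momentum, and as a result the medium screens long jumps. Deng, Kravtsov, Shlyapnikov and Santos \cite{DKSS} found numerically that in one dimension localization survives for $\beta<0$, with a decay exponent that is even in $\beta$. Nosov, Khaymovich and Kravtsov \cite{NKK} explained this duality by inverting the hopping: the eigenvalue equation can be rewritten as an Anderson model whose hopping is $(T_\beta+M)^{-1}$. On the rigorous side, the free resolvent plays a similar role in Aizenman's work \cite{Ai} on energies outside the unperturbed spectrum.

We use this inversion, but it does not reduce the problem to a known theorem. However large $\lambda$ is, the $\ell^1$ norm of the new hopping is not small compared with the new disorder. Moreover, at $\beta=0$ the new kernel is of order $|x|^{-d}(\log|x|)^{-2}$, so none of its fractional powers is summable.

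For summable kernels, Yeung and Oono \cite{YO} conjectured that eigenfunctions decay like the hopping. The lower bound, even in an averaged form, is posed as an open problem in \cite{HMRM}.

\subsection{Main results: pure point spectrum and tail exponents}

\begin{thm}\label{thm:main}
Assume Hypotheses \ref{hyp:T} and \ref{hyp:V}. There is $c_0>0$, depending only on $d$ and $\mu$, such that the following holds whenever $\lambda\ge1/c_0$ and $|\beta|\le c_0$. Set
\[
I=\R\quad\text{if }\beta\ge0,\qquad I=(-\infty,c_0\lambda/|\beta|)\quad\text{if }\beta<0 .
\]
Almost surely, the spectrum of $H_\omega$ in $I$ is pure point and its eigenvalues in $I$ are simple.

In particular, for the hopping $|x-y|^{-d}$ and strong disorder, $\ell^2(\Z^d)$ almost surely has an orthonormal basis of eigenfunctions of $H_\omega$.
\end{thm}

For $\beta<0$ the interval $I$ contains the value $\lambda\omega_x$ at all but a fraction $O(|\beta|)$ of the sites. For $\beta>0$ the new point is only that the disorder threshold does not depend on $\beta$.

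\begin{thm}\label{thm:tails}
In Theorem \ref{thm:main}, let $\mu=\mu_C$ and $\beta\ne0$. Almost surely, every eigenfunction with eigenvalue in $I$ has tail exponent $d+2|\beta|$.
\end{thm}

The lower bound in Theorem \ref{thm:tails} comes from subharmonicity, in the manner of Herman \cite{He}. The same idea gives the Yeung--Oono law in the setting of \cite{HMRM}.

\begin{thm}\label{thm:YO}
Let $\beta>0$, and let $T$ be convolution with a real even kernel satisfying $c|x|^{-d-2\beta}\le|T(x)|\le C|x|^{-d-2\beta}$ for $x\ne0$, with $c>0$. Let the $\omega_x$ be independent with a common bounded, compactly supported density. For all sufficiently large $\lambda$, almost surely every eigenfunction of $T+\lambda V$ has tail exponent $d+2\beta$.
\end{thm}

\begin{rem}
Theorem \ref{thm:main} does not cover compactly supported densities, because the tails of $\mu$ are used in Lemma \ref{lem:apriori}. For bounded potentials, $d\ge3$ and $\beta\le0$, waves of very high energy are scattered only weakly, and we do not expect the whole spectrum to be pure point. Localization in the bulk for such potentials remains open. We also make no claim about energies outside $I$, about $\beta<-c_0$, or about the tails at $\beta=0$.
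\end{rem}

The main technical result is Theorem \ref{thm:crit}. For a smooth kernel of size $\tau_j2^{-jd}$ at distance $2^j$, it gives localization when $\sup_j\tau_j$ is small and $\sum_j\tau_j^{3/5}$ is finite. The sum need not be small.

We add the dyadic pieces of the hopping one at a time, as Molchanov \cite{Mo} and Kritchevski \cite{Kr} do for the hierarchical model. Three estimates replace the exact tree structure of that model.
\begin{itemize}
\item[(a)] The averaged resolvent is bounded in operator norm. This gives Hilbert--Schmidt bounds like those of \cite{AENSS}, but at a fixed energy.
\item[(b)] When the hopping is cut off at distance $2^j$, the Green's function decays on the scale $2^j$, uniformly in $j$. We prove this by a multiscale argument in the spirit of \cite{FS}, in which shorter hops are removed further away than longer ones.
\item[(c)] The Ward identity gives a \emph{second} moment bound for the overlap of a normalized column of the resolvent with a test vector. This is what allows $\tau_j\sim j^{-2}$, the case $\beta=0$.
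\end{itemize}

\subsection{Outline}

Section \ref{sec:apriori} contains (a) and the basic form of (c). Section \ref{sec:range} proves (b), and Section \ref{sec:sum} proves the localization criterion. In Section \ref{sec:dual} we invert the hopping and obtain Theorem \ref{thm:main}. Theorems \ref{thm:tails} and \ref{thm:YO} are proved in Section \ref{sec:tails}.

\section{A priori bounds for extended test vectors}\label{sec:apriori}

Hypothesis \ref{hyp:V} is in force in Sections \ref{sec:apriori}--\ref{sec:sum}. In this section and the next, constants depend only on $d$, on $\min f$, and on the H\"older exponent and norm of $f$. In particular they do not change when $f$ is replaced by a translate.

We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm. A \emph{test operator} is a real matrix $X$ with finitely many nonzero entries and $\|X\|_2\le1$. Its \emph{support} is the set of indices of its nonzero columns. We often use $(\sum a_n)^p\le\sum a_n^p$ for $a_n\geq0$ and $0<p\le1$.

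\begin{lem}\label{lem:apriori}
Let $\Lambda\subseteq\Z^d$, let $S$ be a bounded real symmetric operator on $\ell^2(\Lambda)$, and let $g=(S+V-i\eta)^{-1}$ with $\eta>0$. Define $\sigma_y$ by $g(y,y)=(\omega_y-\sigma_y)^{-1}$, and put $w_y=1+|\sigma_y|$. For all test operators $X,Y$ and all $0<p<1$,
\begin{align}
\|\E g\|&\le C,\label{eq:mean}\\
\E\|XgY^*\|_2^p&\le C_p,\label{eq:ap}\\
\sum_{y\in\Lambda}\E\,\frac{\|Xg\delta_y\|^2}{w_y^2\,\|g\delta_y\|^2}&\le C .\label{eq:ward}
\end{align}
The constants do not depend on $\Lambda$, $S$ or $\eta$.
\end{lem}

\begin{proof}
1. Write $\mu=c\mu_C+(1-c)\mu'$, with $c=\frac12\min f$ and $\mu'$ a probability measure. A bounded holomorphic function on the closed lower half-plane has $\mu_C$-mean equal to its value at $-i$. Let $\Phi(\sigma)=\int(v-\sigma)^{-1}d\mu(v)$ for $\im\sigma>0$. Then
\begin{equation}\label{eq:Phi}
\im\Phi(\sigma)\ge\frac{c}{(1+|\sigma|)^2},\qquad|\Phi(\sigma)|\le\frac{C}{|\sigma+i|}.
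\end{equation}
The first bound follows from $\im\Phi(\sigma)\ge c\im(-i-\sigma)^{-1}$. For the second, put $\zeta=\frac{v-i}{v+i}$ and $z=\frac{\sigma-i}{\sigma+i}$, so that $\frac{\sigma+i}{v-\sigma}=\frac{1-\zeta}{\zeta-z}$. Thus $(\sigma+i)\Phi(\sigma)$ is the Cauchy integral of a H\"older function on the unit circle, and it is bounded.

\smallskip\noindent
2. By strong resolvent convergence it suffices to prove \eqref{eq:mean} for finite $\Lambda$. Let $\tilde\omega_x$ be independent variables with law $c\delta_{-i}+(1-c)\mu'$, and let $\tilde g$ be the resolvent with potential $\tilde\omega$. Since $g$ is bounded and holomorphic in each $\omega_x$ in the lower half-plane, $\E g=\E\tilde g$.

Let $u=\tilde g\phi$. By the Schur complement formula, $u(x)=c_x/(\tilde\omega_x-\tilde\sigma_x)$, where $c_x$ and $\tilde\sigma_x$ do not depend on $\tilde\omega_x$, and $\im\tilde\sigma_x>0$. Averaging over $\tilde\omega_x$ alone and using \eqref{eq:Phi},
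\[
|\E_xu(x)|^2=|c_x\Phi(\tilde\sigma_x)|^2\le\frac{C|c_x|^2}{|\tilde\sigma_x+i|^2}
=\frac Cc\,\E_x\big[1_{\{\tilde\omega_x=-i\}}|u(x)|^2\big].
\]
The equation for $u$ gives $\sum_x1_{\{\tilde\omega_x=-i\}}|u(x)|^2\le\im\langle\phi,u\rangle$. Hence $\|\E u\|^2\le C\im\langle\phi,\E u\rangle\le C\|\phi\|\,\|\E u\|$, which proves \eqref{eq:mean}.

\smallskip\noindent
3. Let $\phi$ be a real unit vector and $F=\langle\phi,g\phi\rangle$. Applying \eqref{eq:mean} to $S+\theta\langle\phi,\cdot\rangle\phi$ gives $\E\im(F^{-1}+\theta)^{-1}\le C$ for all real $\theta$. If $|F^{-1}|\le\varepsilon$, the integral of $\im(F^{-1}+\theta)^{-1}$ over $|\theta|\le2\varepsilon$ is at least $\pi/2$. Therefore $\PP(|F|\ge1/\varepsilon)\le C\varepsilon$.

As $g$ equals its transpose, polarization gives $\E|\langle\phi,g\phi'\rangle|^p\le C_p\|\phi\|^p\|\phi'\|^p$ for real $\phi,\phi'$. Take $\phi=X^*\xi$ and $\phi'=Y^*\xi'$, with $\xi,\xi'$ independent standard Gaussian vectors. For any finite matrix $Z$, the Gaussian mean of $|\langle\xi,Z\xi'\rangle|^p$ is at least $c_p\|Z\|_2^p$. The mean of $\|X^*\xi\|^p$ is at most $1$, and likewise for $Y$. This proves \eqref{eq:ap}.

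\smallskip\noindent
4. Neither $\sigma_y$ nor $g\delta_y/g(y,y)$ depends on $\omega_y$. So the ratio $r_y=\|Xg\delta_y\|^2/\|g\delta_y\|^2$ does not depend on $\omega_y$ either. Since $\eta\|g\delta_y\|^2=\im g(y,y)$,
\[
\eta\,\E\|Xg\delta_y\|^2=\E[r_y\im\Phi(\sigma_y)]\ge c\,\E[r_y/w_y^2].
\]
The sum of the left side over $y$ is $\tr X(\im\E g)X^*\le C$.
\end{proof}

From now on $s=1/50$. The next lemma lets us multiply a small quantity by one that is merely bounded, without any independence.

\begin{lem}\label{lem:holder}
If $\xi,Z\ge0$ satisfy $\E\xi^{1/4}\le C$ and $\E Z^{1/2}\le C$, then $\E(Z\xi)^s\le C'(\E\xi^s)^{9/10}$.
\end{lem}

\begin{proof}
H\"older's inequality gives $\E(Z\xi)^s\le(\E\xi^s)^{9/10}(\E Z^{10s}\xi^s)^{1/10}$. The last factor is bounded, by the Cauchy--Schwarz inequality.
\end{proof}

\section{Decay of the Green's function on the scale of the hopping range}\label{sec:range}

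In this section and the next we consider the following class of kernels. The torus carries its normalized Haar measure.

\begin{hypothesis}\label{hyp:K}
For $j\ge1$, $K_j$ is convolution with a real even function supported in $(-2^j,2^j)^d$. Its symbol satisfies
\[
\|\widehat K_j\|_{L^1(\mathbb T^d)}\le\tau_j2^{-jd},\qquad0<\tau_j\le\varepsilon_0\le3^{-d}.
\]
\end{hypothesis}

In particular $|K_j(x)|\le\tau_j2^{-jd}$ and $\|K_j\|\le2^d\tau_j$.

A \emph{cube of level $j$} is a set $Q=(2^jz+[0,2^j)^d)\cap\Z^d$ with $z\in\Z^d$ and $j\geq1$. Let $\hat Q$ be the set of sites within distance $2^j$ of $Q$. Put $K_Q=\frac12(1_QK_j+K_j1_Q)$. This real symmetric matrix lives on $\hat Q\times\hat Q$, and $K_j$ is the sum of the $K_Q$ of level $j$.

The Fourier representation of $K_j$ writes $1_QK_j1_{\hat Q}$ as an integral of rank-one operators. It shows that the trace norm of $K_Q$ is at most $\|\widehat K_j\|_{L^1}|\hat Q|\le3^d\tau_j$. Hence
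\begin{equation}\label{eq:factor}
K_Q=3^d\tau_j\,B_QJ_QB_Q,
\end{equation}
where $B_Q=(3^d\tau_j)^{-1/2}|K_Q|^{1/2}$ is a symmetric test operator supported in $\hat Q$, and $\|J_Q\|\le1$.

Fix $a\in\R$ and $0<\eta\le1$. For a family $\cN$ of cubes of bounded level, define
\[
A_\cN=\sum_{Q\in\cN}K_Q+a+V-i\eta,\qquad g_\cN=A_\cN^{-1},\qquad\br XY_\cN=\|Xg_\cN Y^*\|_2 .
\]
The bracket is symmetric in the test operators $X$ and $Y$, and it obeys \eqref{eq:ap}.

For $j\ge0$ and real $n\ge1$, let $e_j(n)$ be the supremum of $\E\br XY_\cN^s$ over all families $\cN$ of cubes of level at most $j$, and over all test operators whose supports have diameter at most $3\cdot2^j$ and are at distance at least $n2^j$ from each other. For $j=0$ the family is empty, so $e_0(n)=0$.

\begin{prop}\label{prop:decay}
If $\varepsilon_0$ is small enough, then $e_j(n)\le n^{-100d}$ for all $j\ge0$ and $n\ge1$.
\end{prop}

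A sharp spatial cut would remove too many short hops to give an estimate uniform in $j$. We therefore cut different levels at different distances.

\begin{lem}\label{lem:cone}
Let $j\ge1$, $m\ge10$ and $m_i=m2^{(j-i)/2}$. Suppose that $e_i(m_i/2)\le(m_i/2)^{-100d}$ for $1\le i\le j$. Let $\cN$ be a family of cubes of level at most $j$. Let $X$ be a test operator whose support has diameter at most $3\cdot2^j$ and contains the site $o$, and let $D=\{x:\dist(x,o)\le5m2^j\}$.

Then there are a finite family $\partial\subset\cN$, with $\hat Q\cap D\ne\emptyset$ for $Q\in\partial$, and random variables $\xi_Q\ge0$ depending only on $\omega|_D$, such that
\begin{equation}\label{eq:xi}
\E\xi_Q^{1/2}\le C,\qquad\sum_{Q\in\partial}(\E\xi_Q^s)^{9/10}\le Cm^{-75d},
\end{equation}
and every $\psi\in\cD(V)$ with $A_\cN\psi=0$ on $D$ satisfies
\begin{equation}\label{eq:cone}
\|X\psi\|\le\sum_{Q\in\partial}\xi_Q\|B_Q\psi\| .
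\end{equation}
The same bound holds, in Hilbert--Schmidt norm, for a matrix $\psi$ with finitely many such columns.
\end{lem}

\begin{proof}
1. Put $R_i=\sum_{l=i}^jm_l2^l$, so that $m2^j\le R_i\le4m2^j$. Let $\cC$ consist of the cubes $Q\in\cN$ with $\dist(o,Q)\le R_i$, where $i$ is the level of $Q$. Let $\partial$ consist of the cubes $Q\in\cN\setminus\cC$ for which $\hat Q$ meets $D$. Set $\xi_Q=\br X{B_Q}_\cC$.

All the sets $\hat Q$ with $Q\in\cC$ lie in $D$. Hence $Xg_\cC=Xg_\cC1_D$, and this matrix depends only on $\omega|_D$. If $A_\cN\psi=0$ on $D$, then
\[
X\psi=Xg_\cC A_\cC\psi=-\sum_{Q\in\partial}Xg_\cC K_Q\psi .
\]
Now \eqref{eq:cone} follows from \eqref{eq:factor}, and the first bound in \eqref{eq:xi} is \eqref{eq:ap}.

\smallskip\noindent
2. Let $Q\in\partial$ have level $i$, and let $\cC_i$ consist of the cubes of $\cC$ of level at most $i$. The resolvent identity gives
\begin{equation}\label{eq:res}
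\xi_Q\le\br X{B_Q}_{\cC_i}+\sum_{Q'\in\cC\setminus\cC_i}\br X{B_{Q'}}_\cC\,\br{B_{Q'}}{B_Q}_{\cC_i}.
\end{equation}
The set $\hat Q$ is at distance at least $R_i-2^i$ from $o$. If $Q'\in\cC$ has level $l>i$, then $\hat Q'$ lies within $R_l+2^{l+1}$ of $o$. Since $R_i-R_l\ge m_{l-1}2^{l-1}$ and $m\ge10$,
\[
\dist(\hat Q,\hat Q')\ge(m_{l-1}-5)2^{l-1}\ge\tfrac12m_i2^i.
\]
The support of $X$ is at distance at least $(m-4)2^j\ge\frac12m_i2^i$ from $\hat Q$.

\smallskip\noindent
3. We have $m2^{j-i}\le m_i^2$. So there are at most $Cm_i^{2d}$ cubes in $\cC\setminus\cC_i$, and at most $Cm_i^{2d}$ cubes of level $i$ in $\partial$. Each of $X$ and $B_{Q'}$ is a sum of at most $Cm_i^{2d}$ test operators, obtained by restricting its columns to cubes of level $i$. Splitting them in this way in the $\cC_i$-brackets of \eqref{eq:res}, and using Lemma \ref{lem:holder}, we get
\[
\E\xi_Q^s\le Cm_i^{4d}(m_i/2)^{-90d}.
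\]
The sum in \eqref{eq:xi} is therefore at most $C\sum_{i\le j}m_i^{6d-81d}\le Cm^{-75d}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:decay}]
We use induction on $j$. Assume the claim for all levels below $j$, and let $X,Y,\cN$ be as in the definition of $e_j(n)$.

\smallskip\noindent
1. \emph{Large $n$.} Let $n\ge200$, and suppose that the claim at level $j$ holds for the argument $n/40$. Apply Lemma \ref{lem:cone} with $m=n/20$ to $X$ and to $Y$. This gives data $D,\partial,\xi_Q$ and $D',\partial',\xi'_{Q'}$. The boxes $D$ and $D'$ are at distance at least $n2^j/2$, so no $\hat Q$ meets both.

Use \eqref{eq:cone} for $X$ with $\psi=g_\cN Y^*$, and then for $Y$ with $\psi=g_\cN B_Q$. This gives
\[
\br XY_\cN\le\sum_{Q\in\partial}\sum_{Q'\in\partial'}\xi_Q\,\xi'_{Q'}\br{B_Q}{B_{Q'}}_\cN .
\]
The variables $\xi_Q$ and $\xi'_{Q'}$ are independent. By Lemma \ref{lem:holder} and \eqref{eq:xi},
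\[
e_j(n)\le C(n/20)^{-150d}.
\]
This is at most $n^{-100d}$ once $n\ge n_1$, where $n_1\ge200$ depends neither on $j$ nor on $\varepsilon_0$.

\smallskip\noindent
2. \emph{The range $1\le n\le n_1$.} Let $\cN'$ consist of the cubes of $\cN$ of level below $j$. By the resolvent identity and \eqref{eq:factor},
\[
\br XY_\cN\le\br XY_{\cN'}+3^d\varepsilon_0\sum_{Q\text{ of level }j}\br X{B_Q}_{\cN'}\br{B_Q}Y_\cN .
\]
A set of diameter $3\cdot2^j$ splits into $3^d$ sets of diameter at most $3\cdot2^{j-1}$. Hence $\E\br XY_{\cN'}^s\le9^d(2n)^{-100d}\le\frac12n^{-100d}$. The same estimate applies to $\br X{B_Q}_{\cN'}$ when $\hat Q$ is at distance at least $2^j$ from the support of $X$. For the boundedly many other cubes we use \eqref{eq:ap}.

By Lemma \ref{lem:holder}, the sum over $Q$ has a bounded moment of order $s$. Thus
\[
e_j(n)\le\tfrac12n^{-100d}+C\varepsilon_0^s .
\]
Choose $\varepsilon_0$ so that $C\varepsilon_0^s\le\frac12n_1^{-100d}$. The claim at level $j$ then holds on $[1,n_1]$. Step 1 extends it to $[1,40^kn_1]$ for every $k$.
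\end{proof}

We fix this $\varepsilon_0$. Lemma \ref{lem:cone} is now available for all $j\geq1$ and $m\ge10$.

\section{Square summability of the Green's function}\label{sec:sum}

\begin{thm}\label{thm:crit}
Assume Hypotheses \ref{hyp:V} and \ref{hyp:K}, with $\varepsilon_0$ as in Proposition \ref{prop:decay}. Suppose that
\[
\sum_j\tau_j^{3/5}<\infty,
\]
and let $K=\sum_jK_j$. For every $a\in\R$, almost surely $(K+a+V-i\eta)^{-1}\delta_0$ converges in $\ell^2$, as $\eta\downarrow0$, to a solution $u\in\cD(V)$ of $(K+a+V)u=\delta_0$.
\end{thm}

In this section constants may also depend on $a$ and on the sequence $(\tau_j)$, but never on $\eta\in(0,1]$. We call a random variable \emph{tight} if it is bounded in probability, uniformly in $\eta$.

Let $g_j$ be the resolvent $g_\cN$ for the family of all cubes of level at most $j$. Its hopping term $K_1+\dots+K_j$ is translation invariant, and $g_0$ is diagonal. Let $w_{j,y}$ be the weight of Lemma \ref{lem:apriori} for $g_j$.

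By the Schur complement formula, the corresponding $\sigma_y$ is a bounded constant plus a quadratic form of the resolvent on $\Z^d\setminus\{y\}$. This form is evaluated on a column of $K_1+\dots+K_j$, and these columns have bounded norm. So \eqref{eq:ap} gives
\begin{equation}\label{eq:w}
\E w_{j,y}^{1/2}\le C .
\end{equation}

\subsection{The effect of one scale}

\begin{lem}\label{lem:source}
Let $j\ge1$ and $l\in\{j-1,j\}$. Let $y$ be uniformly distributed on a translate $\Gamma$ of a cube of level $j$, independently of $\omega$. For any cube $Q$ put
\[
\Upsilon_Q=2^{jd/2}\,\frac{\|B_Qg_l\delta_y\|}{w_{l,y}\|g_l\delta_y\|},\qquad\Xi_Q=2^{-jd/2}\|g_jB_Q\|_2 .
\]
If $Q$ has level $j$ and $\langle Q\rangle=1+2^{-j}\dist(\hat Q,\Gamma)$, then
\[
\E\Upsilon_Q^{12/7}\le C\langle Q\rangle^{-10d},\qquad\E\,\Xi_Q^{12/13}\le C .
\]
\end{lem}

\begin{proof}
Since $|\Gamma|=2^{jd}$, \eqref{eq:ward} gives $\E\Upsilon_{Q'}^2\le C$ for cubes $Q'$ of every level. This settles the first bound when $\langle Q\rangle\le201$.

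Otherwise apply Lemma \ref{lem:cone} to $X=B_Q$ with $m=(\langle Q\rangle-1)/20$. The box $D$ does not meet $\Gamma$, so \eqref{eq:cone} applies to $\psi=g_l\delta_y$ and gives $\Upsilon_Q\le\sum_{Q'\in\partial}\xi_{Q'}\Upsilon_{Q'}$. By Lemma \ref{lem:holder}, $\E\Upsilon_Q^s\le C\langle Q\rangle^{-75d}$. Interpolating between the exponents $s$ and $2$ puts a weight at least $1/7$ on this estimate, which proves the first bound.

For the second bound, note that
\[
\Xi_Q\le\sum_{Q'\text{ of level }j}\big\|2^{-jd/2}1_{Q'}\,g_jB_Q\big\|_2 ,
\]
and that $2^{-jd/2}1_{Q'}$ is a test operator. Interpolate between Proposition \ref{prop:decay} and \eqref{eq:ap} with $p=25/26$. The moment of order $12/13$ of the term $Q'$ is then at most $C(1+2^{-j}\dist(Q',\hat Q))^{-100d/26}$, which is summable over $Q'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:crit}}

Let $u_j=g_j\delta_0$ and $w_j=w_{j,0}$. Then $u_j-u_{j-1}=-g_jK_ju_{j-1}$. Define
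\[
Z_j=\frac{\|u_j-u_{j-1}\|}{\|u_{j-1}\|},\qquad Z_j'=\frac{\|K_ju_{j-1}\|}{\|u_{j-1}\|}.
\]

\noindent
1. \emph{Moment bounds.} By translation invariance, the joint law of $(Z_j,Z_j',w_{j-1})$ does not change if the source $\delta_0$ is replaced by $\delta_y$, with $y$ as in Lemma \ref{lem:source}. After this replacement, \eqref{eq:factor} gives, with $l=j-1$ and sums over cubes of level $j$,
\[
\frac{Z_j}{w_{j-1}}\le3^d\tau_j\sum_Q\Xi_Q\Upsilon_Q,\qquad\frac{Z_j'}{w_{j-1}}\le2^{-jd/2}\sum_Q\Upsilon_Q .
\]
Since $\frac{13}{12}+\frac7{12}=\frac53$, H\"older's inequality yields $\E(\Xi_Q\Upsilon_Q)^{3/5}\le C\langle Q\rangle^{-7d/2}$. Hence
\begin{equation}\label{eq:Z}
\E(Z_j/w_{j-1})^{3/5}\le C\tau_j^{3/5},\qquad\E(Z_j'/w_{j-1})^{1/2}\le C2^{-jd/4}.
\end{equation}
Together with \eqref{eq:w} and the Cauchy--Schwarz inequality, this gives
\begin{equation}\label{eq:Z2}
\E\log(1+Z_j)\le4\,\E Z_j^{1/4}\le C\tau_j^{1/4},\qquad\E(Z_j')^{1/4}\le C2^{-jd/8}.
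\end{equation}
The first bound in \eqref{eq:Z} is summable in $j$, but the first bound in \eqref{eq:Z2} need not be. We must therefore show that $\sup_jw_j$ is tight.

\smallskip\noindent
2. \emph{Subexponential growth.} Let
\[
U=\log^+\|u_0\|+\sum_{j\ge1}j^{-3/4}\log(1+Z_j).
\]
By H\"older's inequality, $\sum j^{-3/4}\tau_j^{1/4}\le(\sum j^{-9/7})^{7/12}(\sum\tau_j^{3/5})^{5/12}<\infty$. So $\E U\le C$. Since $\|u_j\|\le(1+Z_j)\|u_{j-1}\|$, we have $\|u_i\|\le\exp(Uj^{3/4})$ for $0\le i\le j$ and $j\ge1$.

\smallskip\noindent
3. \emph{The weights.} As $g_j$ equals its transpose,
\[
|u_j(0)-u_{j-1}(0)|\le\|u_j\|\,\|K_ju_{j-1}\|\le Z_j'\exp(2Uj^{3/4}).
\]
By \eqref{eq:Z2}, $\sum_j2^{j/4}Z_j'$ is tight. Therefore so is
\[
U'=\sum_j2^{j/8}|u_j(0)-u_{j-1}(0)| .
\]
Moreover $|u_J(0)|^{-1}\le|\omega_0|+w_J$ is tight uniformly in $J$, by \eqref{eq:w}.

Given $\varepsilon>0$, choose $L$ such that $\PP(U'>L)\le\varepsilon$ and $\PP(|u_J(0)|<2/L)\le\varepsilon$ for all $J$. Then choose $J$ with $L2^{-J/8}\le1/L$. With probability at least $1-2\varepsilon$ we have $|u_j(0)|\ge1/L$ for every $j\ge J$, and hence $w_j\le1+|\omega_0|+L$ for those $j$. The finitely many remaining $w_j$ are tight by \eqref{eq:w}. Thus $\sup_jw_j$ is tight.

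\smallskip\noindent
4. \emph{Conclusion.} By \eqref{eq:Z}, $\sum_jZ_j/w_{j-1}$ is tight. So $\sum_jZ_j$ is tight by Step 3, and so is
\[
\sup_j\|u_j\|\le\|u_0\|\exp\Big(\sum_jZ_j\Big).
\]
The series $\sum K_j$ converges in norm. Hence $u_j\to(K+a+V-i\eta)^{-1}\delta_0$, and the norm of this limit is tight. That norm increases as $\eta$ decreases, so it is almost surely bounded as $\eta\downarrow0$. The spectral theorem now gives the stated convergence and the equation for $u$.\qed

\subsection{A pointwise upper bound}

\begin{prop}\label{prop:upper}
In Theorem \ref{thm:crit}, suppose that $\tau_j\le C2^{-\kappa j}$ with $0<\kappa<1$. Then
\[
\sup_{x\ne0}\E\log^+\big(|x|^{d+\kappa}|u(x)|\big)<\infty .
\]
\end{prop}

\begin{proof}
Fix $x\ne0$ and $\eta$, and define $\zeta_j\ge0$ by
\[
|u_j(x)-u_{j-1}(x)|=\zeta_j\,w_{j,x}w_{j-1,0}\,\|g_j\delta_x\|\,\|g_{j-1}\delta_0\| .
\]
The left side equals $|\langle\delta_x,g_jK_jg_{j-1}\delta_0\rangle|$. The law of $\zeta_j$ is unchanged if both $0$ and $x$ are shifted by a uniformly distributed point of a cube of level $j$. After this shift, \eqref{eq:factor} gives $\zeta_j\le3^d\tau_j2^{-jd}\sum_Q\Upsilon_Q\Upsilon_Q'$, where $\Upsilon_Q$ and $\Upsilon'_Q$ belong to the two sources.

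By Lemma \ref{lem:source}, $\E(\Upsilon_Q\Upsilon_Q')^{1/2}\le C(\langle Q\rangle\langle Q\rangle')^{-2d}$, where $\langle Q\rangle'$ refers to the second source. Summing over $Q$,
\[
\E\zeta_j^{1/2}\le C2^{-j(d+\kappa)/2}(1+2^{-j}|x|)^{-2d}.
\]
Let $\Theta=\sum_j\zeta_jw_{j,x}w_{j-1,0}$. By \eqref{eq:w} and H\"older's inequality,
\[
\E\Theta^{1/8}\le C\sum_j\big[2^{-j(d+\kappa)}(1+2^{-j}|x|)^{-4d}\big]^{1/8}\le C|x|^{-(d+\kappa)/8}.
\]
Since $u_0(x)=0$, we have $|\lim_ju_j(x)|\le\Theta\,\sup_j\|g_j\delta_x\|\,\sup_j\|g_j\delta_0\|$. The positive part of the logarithm of each supremum has bounded mean, by \eqref{eq:Z2} and $\sum\tau_j^{1/4}<\infty$. This proves the bound uniformly in $\eta$, and Fatou's lemma gives it for $u$.
\end{proof}

\section{Inversion of the hopping term and pure point spectrum}\label{sec:dual}

We return to \eqref{eq:H}, under Hypotheses \ref{hyp:T} and \ref{hyp:V}.

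\begin{lem}\label{lem:sa}
Almost surely, $T_\beta+\lambda V$ is essentially self-adjoint on $\cD(T_\beta)\cap\cD(V)$.
\end{lem}

\begin{proof}
Let $T^{(n)}$ have symbol $t\,1_{\{|t|\le n\}}$, and let $G_n=(T^{(n)}+\lambda V-i)^{-1}$. By translation covariance, a row and a column of $T^{(n)}G_n$ have the same mean square norm. Hence
\[
\E\|T^{(n)}G_n\delta_0\|^2=\E\|G_n^*T^{(n)}\delta_0\|^2\le\|t\|_{L^2}^2 .
\]
By Fatou's lemma, almost surely there is a subsequence along which $G_n\delta_0$ and $T^{(n)}G_n\delta_0$ converge weakly. The first limit $\phi$ lies in $\cD(T_\beta)$, and the second limit is $T_\beta\phi$. The equation $(T_\beta+\lambda V-i)\phi=\delta_0$ holds at every site, so $\phi\in\cD(V)$. By translation and complex conjugation, both operators $T_\beta+\lambda V\pm i$ have dense range.
\end{proof}

\subsection{The symbol and its inverse}

Put $r=d+2\beta$ and write $|x|^{-r}=\Gamma(r/2)^{-1}\int_0^\infty e^{-v|x|^2}v^{r/2-1}dv$. Poisson summation in the range $v\le1$ gives
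\begin{equation}\label{eq:ewald}
t(k)=\frac{\pi^{d/2}}{\Gamma(r/2)}\int_0^1e^{-|k|^2/4v}\,v^{\beta-1}\,dv+h(k),\qquad k\in[-\pi,\pi]^d\setminus\{0\}.
\end{equation}
Here $h$ is even and smooth, and each of its derivatives is bounded uniformly in $|\beta|\le1/8$. The function $t$ is smooth on $\mathbb T^d\setminus\{0\}$.

Let $\kappa=2|\beta|$. Fix an even function $\chi\in C_c^\infty((-1,1)^d)$ that equals $1$ near $0$, and put $\chi_j(x)=\chi(2^{-j}x)-\chi(2^{1-j}x)$. Then $\sum_{j\ge1}\chi_j=1$ on $\Z^d\setminus\{0\}$.

\begin{lem}\label{lem:inverse}
Let $\beta\le0$. There are $M_0$ and $C$, depending only on $d$, such that the following holds for $M\ge M_0$. The operator $P=(T_\beta+M)^{-1}$ is bounded, and the kernels $P_j(x)=\chi_j(x)P(x)$ satisfy $\|\widehat P_j\|_{L^1}\le2^{-jd}\pi_j$, where
\[
\sup_j\pi_j\le C\Big(\frac1{M^2}+\frac\kappa M\Big).
\]
As $j\to\infty$, $\pi_j=O(j^{-2})$ if $\beta=0$, and $\pi_j=O(2^{-\kappa j})$ if $\beta<0$.
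\end{lem}

\begin{proof}
1. Let $\ell(k)=\int_{\min(|k|,1)}^1v^{-\kappa-1}dv$, so that $|k|^{-\kappa}\le1+\kappa\ell(k)$. Restricting the integral in \eqref{eq:ewald} to $v\ge|k|^2$, and separately differentiating under it, we obtain
\[
t\ge c\ell-C,\qquad|\partial^\alpha t(k)|\le C_\alpha|k|^{-\kappa-|\alpha|}\quad(|\alpha|\ge1),
\]
uniformly in $\beta$. For $M\ge M_0$ we thus have $t+M\ge c(M+\ell)$. By the chain rule, $\widehat P=(t+M)^{-1}$ satisfies
\[
|\partial^\alpha\widehat P(k)|\le C_\alpha|k|^{-|\alpha|}\,b(k),\qquad b=\frac{1+\kappa\ell}{(M+\ell)^2}\qquad(|\alpha|\ge1).
\]
For $i\ge1$ let $b_i$ be the supremum of $b$ over $2^{-i-1}\le|k|\le2^{-i+1}$, and let $b_0$ be its supremum over $|k|\ge1/2$. Then $b_i\le M^{-2}+\kappa/M$. Also $b_i=O(i^{-2})$ if $\kappa=0$, and $b_i=O(2^{-\kappa i})$ if $\kappa>0$.

\smallskip\noindent
2. Let $\Pi_j$ multiply the Fourier coefficients of a function on $\mathbb T^d$ by $\chi_j$. The $\chi_j$ are dilates of one smooth function with compact support away from $0$. Therefore $\Pi_j1=0$, and
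\[
\|\Pi_jq\|_{L^1}\le C\|q\|_{L^1},\qquad\|\Pi_jq\|_{L^1}\le C2^{-2dj}\|\Delta^dq\|_{L^1}.
\]
Take $q=\widehat P-\widehat P(k_j)$ with $|k_j|=2^{-j}$, so that $\widehat P_j=\Pi_jq$. Let $\theta_j(k)=\theta(2^jk)$, where $\theta$ is smooth, equals $1$ for $|k|\le1/2$, and vanishes for $|k|\ge1$.

For $2^{-i-1}\le|k|\le2^{-i}$ and $i\ge j$ we have $|q(k)|\le C(b_j+\dots+b_i)$. Consequently
\[
\|\theta_jq\|_{L^1}\le C\sum_{i\ge j}2^{-id}b_i,\qquad
\|\Delta^d((1-\theta_j)q)\|_{L^1}\le C\sum_{i\le j}2^{id}b_i .
\]
So we may take $\pi_j=C\sum_i2^{-d|i-j|}b_i$, which has the required properties.
\end{proof}

\begin{prop}\label{prop:solve}
If $c_0$ is small enough, then under the assumptions of Theorem \ref{thm:main} the following holds for each $E\in I$. Almost surely there is $\phi_E\in\cD(H_\omega)$ with $(H_\omega-E)\phi_E=\delta_0$.
\end{prop}

\begin{proof}
1. \emph{The case $\beta>0$.} Take $K_j(x)=\lambda^{-1}\chi_j(x)|x|^{-d-2\beta}$ and $a=-E/\lambda$. These kernels are dilates of one smooth function, up to the factor $\lambda^{-1}2^{-j(d+\kappa)}$. So Hypothesis \ref{hyp:K} holds with $\tau_j=C\lambda^{-1}2^{-\kappa j}$. Theorem \ref{thm:crit} applies, and $\phi_E=u/\lambda$.

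\smallskip\noindent
2. \emph{The case $\beta\le0$.} Put
\[
M=\lambda+|E|,\qquad\gamma=\frac{E+M}\lambda,\qquad N=\lambda(1+\gamma^2),\qquad W_x=\frac1{E+M-\lambda\omega_x}.
\]
Then $M\ge M_0$ if $c_0$ is small, and
\[
NW_x=\gamma+\omega_x',\qquad\omega_x'=\frac{1+\gamma\omega_x}{\gamma-\omega_x}=\tan\big(\arctan\omega_x+\arctan(1/\gamma)\big).
\]
The variables $\omega_x'$ satisfy Hypothesis \ref{hyp:V} with a translate of $f$. They therefore have the same constant $\varepsilon_0$. Let $V'$ and $W$ denote multiplication by $\omega'$ and by $(W_x)$. Then
\begin{equation}\label{eq:dual}
N(W-P)=K+a+V',\qquad K_j=-NP_j,\qquad a=\gamma-NP(0).
\end{equation}
If $E\le0$, then $N=2\lambda$ and $M\ge\lambda$. If $E>0$, then $N\le5M^2/\lambda$. In both cases Lemma \ref{lem:inverse} shows that $\tau_j=N\pi_j$ satisfies
\[
\sup_j\tau_j\le C\Big(\frac1\lambda+\kappa+\frac{\kappa\max(E,0)}\lambda\Big)\le5Cc_0\le\varepsilon_0 .
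\]
Also $\sum\tau_j^{3/5}<\infty$, since $\tau_j=O(j^{-2})$. Theorem \ref{thm:crit} gives, almost surely, a vector $u\in\ell^2$ with $N(W-P)u=\delta_0$.

\smallskip\noindent
3. Let $\psi=NPu=NWu-\delta_0$. The first expression shows that $\psi\in\cD(T_\beta)$ and $(T_\beta+M)\psi=Nu$. The second shows that
\[
(E+M-\lambda V)\psi=Nu-W_0^{-1}\delta_0\in\ell^2,
\]
so $\psi\in\cD(V)$. Subtracting, $(H_\omega-E)\psi=W_0^{-1}\delta_0$. We take $\phi_E=W_0\psi$, and note that
\begin{equation}\label{eq:phi}
\phi_E(x)=NW_0W_x\,u(x)\qquad(x\ne0).\qedhere
\end{equation}
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We use two facts from Simon and Wolff \cite{SW}. Let $H$ be self-adjoint, and let $\nu_\theta$ be the spectral measure of $\delta_0$ for $H+\theta\langle\delta_0,\cdot\rangle\delta_0$.
\begin{itemize}
\item If $\delta_0$ is in the range of $H-E$ for almost every $E\in I$, then $\nu_\theta$ is pure point in $I$ for almost every $\theta$.
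\item A fixed set of Lebesgue measure zero has $\nu_\theta$-measure zero for almost every $\theta$.
\end{itemize}

\begin{lem}\label{lem:transfer}
Let $H_\omega=T+\lambda V$ be almost surely self-adjoint, where $T$ is translation invariant and the $\omega_x$ are independent with a common density. Suppose that for almost every $E$ in an interval $I$ there is, almost surely, a solution $\phi_E\in\cD(H_\omega)$ of $(H_\omega-E)\phi_E=\delta_0$. Then almost surely the spectrum in $I$ is pure point, with simple eigenvalues.

If, for almost every $E\in I$, $\phi_E$ almost surely has tail exponent $p$, then almost surely so does every eigenfunction with eigenvalue in $I$.
\end{lem}

\begin{proof}
Let $\bar\omega$ be a sample of the potential, and obtain $\omega$ from it by resampling the coordinate at $0$. Let $\mathcal Z$ consist of the eigenvalues of $H_{\bar\omega}$, together with the energies in $I$ at which the assumption fails for $\bar\omega$. By Fubini's theorem, $\mathcal Z$ is almost surely a null set. By the two facts above, the spectral measure of $\delta_0$ for $H_\omega$ is almost surely pure point in $I$ and gives no weight to $\mathcal Z$.

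Let $E\in I$ be an atom of this measure, and let $H_\omega\varphi=E\varphi$. Then
\[
(H_{\bar\omega}-E)\varphi=\lambda(\bar\omega_0-\omega_0)\varphi(0)\delta_0 .
\]
Since $E\notin\mathcal Z$, $\varphi$ is a multiple of the solution $\phi_E$ for $\bar\omega$. So $E$ is simple, and $\varphi$ inherits the tail exponent.

The same argument applies at every site. This proves the lemma, because the vectors $\delta_x$ span $\ell^2(\Z^d)$ and every eigenvalue is an atom of the spectral measure of some $\delta_x$.
\end{proof}

Theorem \ref{thm:main} follows from Lemma \ref{lem:sa}, Proposition \ref{prop:solve} and Lemma \ref{lem:transfer}.\qed

\section{Lower bounds and eigenfunction tails}\label{sec:tails}

By Lemma \ref{lem:transfer}, the tail exponent is $p$ as soon as the sum \eqref{eq:tail} for $\varphi=\phi_E$ is finite for almost every $(E,\omega)$. Since $\sum_{|x|\geq2}|x|^{-d}(\log|x|)^{-3/2}$ converges, it is enough to bound the mean of $\big|\log(|x|^p|\phi_E(x)|)\big|$ uniformly for large $x$.

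\subsection{Proof of Theorem \ref{thm:tails}}

Fix $E\in I$, and let $K,a,u$ be as in the proof of Proposition \ref{prop:solve}. In both cases the potential has the law $\mu_C$, because $f\equiv1$ is translation invariant, and $\tau_j=O(2^{-\kappa j})$. In view of \eqref{eq:phi} and $\E\big|\log|W_0|\big|<\infty$, it suffices to show that
\begin{equation}\label{eq:logbound}
\sup_{|x|>R}\E\,\big|\log\big(|x|^{d+\kappa}|u(x)|\big)\big|<\infty
\end{equation}
for some $R$. Proposition \ref{prop:upper} controls the positive part of the logarithm. It remains to bound its mean from below.

In a finite volume and for $\eta>0$, the Green's function is bounded and holomorphic in each potential variable in the lower half-plane. Its logarithm is subharmonic. So its Cauchy mean is at least the value obtained by setting all these variables equal to $-i$. Let the volume tend to $\Z^d$, and then let $\eta\downarrow0$. The positive parts of the logarithms are uniformly integrable by \eqref{eq:ap}, so Fatou's lemma gives
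\begin{equation}\label{eq:jensen}
\E\log|u(x)|\ge\log\big|(K+a-i)^{-1}(x,0)\big| .
\end{equation}

We now extend the integral in \eqref{eq:ewald} to $(0,\infty)$, after subtracting $1$ from the exponential if $\beta>0$. This shows that near $k=0$,
\[
t(k)=c|k|^{2\beta}+\tilde h(k),
\]
with $c\ne0$ and $\tilde h$ smooth and even. The symbol of $K+a$ is a nonconstant real affine function of $t$ when $\beta>0$, and of $(t+M)^{-1}$ when $\beta<0$. In both cases the symbol of $(K+a-i)^{-1}$ is smooth away from $0$, and near $0$ it has the form
\[
c_1+c_2|k|^\kappa+q(k),\qquad c_2\ne0,\qquad|\partial^\alpha q(k)|\le C_\alpha|k|^{2\kappa-|\alpha|}.
\]
For $0<\kappa<2$, the Fourier transform of $|k|^\kappa$ away from the origin is a nonzero multiple of $|x|^{-d-\kappa}$. A dyadic decomposition and integration by parts show that $q$ contributes $O(|x|^{-d-2\kappa})$. Hence
\[
(K+a-i)^{-1}(x,0)=c_3|x|^{-d-\kappa}(1+o(1)),\qquad c_3\ne0 .
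\]
With \eqref{eq:jensen}, this proves \eqref{eq:logbound}.\qed

\subsection{Proof of Theorem \ref{thm:YO}}

Let $r=d+2\beta$ and $G(z)=(T+\lambda V-z)^{-1}$, and fix $p\in(d/r,1)$. By \cite[Theorem 2.3]{HMRM}, for all sufficiently large $\lambda$,
\begin{equation}\label{eq:FM}
\E|G(x,0;z)|^p\le C|x|^{-pr}\qquad(x\ne0,\ \im z>0).
\end{equation}
The bound is stated there for finite cubes, uniformly in the cube, and it passes to $\Z^d$ by Fatou's lemma. The moment $\E|G(0,0;z)|^p$ is bounded as well, since the density is bounded. So $\E\|G(z)\delta_0\|^p\le C$. For each real $E$, the solution $\phi_E=G(E+i0)\delta_0$ therefore exists almost surely.

Let $F_x(z)=G(x,0;z)/T(x)$ for $x\neq0$, and let $z_0=iy$ with $y$ large and fixed. Expand $G(z_0)$ in powers of the off-diagonal part of $T$. The $n$-fold convolution of $(1+|x|)^{-r}$ is at most $C^n(1+|x|)^{-r}$. Hence
\[
F_x(z_0)=-z_0^{-2}(1+O(1/y)),
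\]
uniformly in $x$ and $\omega$.

The function $F_x$ is a linear combination of Herglotz functions. After mapping the half-plane to the disc it thus lies in the Hardy space $H^{1/2}$. Let $\nu$ be the harmonic measure of the upper half-plane at $z_0$. By Jensen's inequality,
\[
\int\log|F_x(E+i0)|\,d\nu(E)\ge\log|F_x(z_0)|\ge-C .
\]
On the other hand, \eqref{eq:FM} gives $\E\log^+|F_x(E+i0)|\le C$. It follows that
\[
\sup_{x\ne0}\int\E\,\big|\log\big(|x|^r|\phi_E(x)|\big)\big|\,d\nu(E)<\infty .
\]
Since $\nu$ is equivalent to Lebesgue measure, Lemma \ref{lem:transfer} completes the proof.\qed

\end{document}
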